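\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dd}{\mathinner{\ldotp\ldotp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mwt}{\mathsf{mwt}}
\newcommand{\OPT}{\mathsf{opt}}
\newcommand{\MWT}{\textsf{Convex MWT}}
\newcommand{\ST}{\textsf{Succinct Triangle}}
\newcommand{\DL}{\textsf{Dyadic Labeling}}
\newcommand{\V}{\mathcal{V}}

\title{Minimum-Weight Triangulation of Convex Polygons\\ Is as Hard as Minimum-Weight Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A minimum-weight triangulation of a convex polygon is a triangulation whose total Euclidean edge length is smallest. The dynamic program of Gilbert (1979) and Klincsek (1980) finds one in $O(n^3)$ time. It has long been asked whether the geometry of the problem permits a faster algorithm, as the structure of the weights does for optimal search trees and matrix chains.

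We give the first fine-grained hardness result for this problem. Minimum-weight $3k$-clique on $N$ nodes reduces to triangulating one convex polygon with $N^{k+O(1)}$ vertices and polynomially bounded integer coordinates. Hence the exponent $3$ is optimal for combinatorial algorithms under the combinatorial $k$-clique hypothesis. With no hypothesis, the exponent of the problem lies between those of minimum-weight clique, suitably normalized, and of the $(\min,+)$ product. A truly subquadratic algorithm would also yield polynomial savings for Orthogonal Vectors and exponential savings for branching-program satisfiability. Our polygons are almost flat. The leading term of the weight fixes the shape of the triangulation, and the next term enforces linear equations among the positions of its vertices.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{triangulation} of a convex polygon is a partition of the polygon into triangles by non-crossing diagonals. Its \emph{weight} is the total Euclidean length of its edges, including the sides of the polygon. Minimizing the weight is a classical task in computational geometry~\cite{BE95}. For arbitrary planar point sets, Mulzer and Rote~\cite{MR08} proved that it is NP-hard. For polygons, Gilbert~\cite{Gil79} and Klincsek~\cite{Kli80} solved it in $O(n^3)$ time, and their algorithm has become a textbook example of dynamic programming over intervals~\cite{CLR90}.

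\subsubsection*{Faster interval dynamic programs.}
Several recurrences of the same shape can be evaluated much faster. Optimal binary search trees take $O(n^2)$ time~\cite{Knu71}, as does a broad class of recurrences that obey the quadrangle inequality~\cite{Yao80}. Optimal alphabetic trees~\cite{HT71} and matrix-chain orderings~\cite{HS82} take $O(n\log n)$ time, and the latter problem is itself a triangulation problem for convex polygons, with a different cost. For the Euclidean cost, Levcopoulos and Krznaric~\cite{LK98} gave a linear-time $(1+\eps)$-approximation for every fixed $\eps>0$, but no comparable exact algorithm has been found. Eppstein's 1997 list of open problems~\cite{Epp97} asks whether the convex case can be solved in $o(n^3)$ time, and notes that the speed-up of Knuth and Yao does not appear to apply.

\subsubsection*{Fine-grained lower bounds.}
Reductions from clique problems explain the cost of context-free parsing~\cite{ABV15} and of weighted tree edit distance~\cite{BGMW20}. The work closest to ours is by Alman, Turok, Yu, and Zhang~\cite{ATYZ24}, who study the triangulation recurrence when the triangle costs form a tensor supplied with the input. They reduce satisfiability to tensors of slightly super-constant rank, and all-pairs shortest paths (APSP) to tensors of slice rank~$3$. Both reductions rely on the freedom to choose the costs. In the Euclidean problem, all costs are determined by $2n$ coordinates, and we know of no earlier superlinear lower bound, even a conditional one for non-convex polygons.

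The status of such bounds changed in 2026. Alman and Vassilevska Williams~\cite{AVW26} found truly subcubic algorithms for APSP and the $(\min,+)$ product, and refutations of the Exponential Time Hypothesis and of the algebraic $k$-clique hypothesis have been announced (see the accounts in~\cite{Fis26,Wit26}). We therefore state our results as reductions that preserve exponents, and we reduce from a general problem that contains several standard ones.

\subsection{The convex minimum-weight triangulation problem.}
Let $\mwt(P)$ be the smallest weight of a triangulation of $P$. In \MWT, the input is a strictly convex polygon $P$, given by its vertices $p_0,\ldots,p_{n-1}\in\Z^2$ in boundary order, and the output is any number within distance $1$ of $\mwt(P)$. The tolerance ensures that hardness does not come from comparing sums of square roots. An algorithm that outputs an optimal triangulation solves \MWT{} with $\tilde O(n)$ additional time. We work in the word RAM, and a running time stated only in terms of $n$ is meant to hold for every fixed polynomial bound on the input numbers.

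\subsubsection*{The dynamic program and $(\min,+)$ products.}
Let $A[i,j]$ be the smallest weight of a triangulation of $p_i,\ldots,p_j$. Then $A[i,i+1]=|p_ip_{i+1}|$ and, for $j\ge i+2$,\footnote{We write $[i\dd j]$ for the set of integers from $i$ to $j$. A round bracket excludes the corresponding endpoint.}
\begin{equation}\label{eq:dp}
A[i,j]=|p_ip_j|+\min_{m\in(i\dd j)}\bigl(A[i,m]+A[m,j]\bigr).
\end{equation}
Valiant's technique~\cite{Val75} evaluates such recurrences through $(\min,+)$ products, so~\cite{AVW26} implies an $O(n^{2.9995})$-time algorithm for \MWT{} (see Section~\ref{sec:upper}). This answers the literal form of Eppstein's question, but it treats the distances as arbitrary numbers. It leaves open whether the geometry helps, and in particular whether there is a quadratic or near-linear algorithm.

\subsubsection*{Our results.}
We show that convex polygons can simulate minimum-weight triangle detection in any graph whose weights are computed by small branching programs. The $(\min,+)$ product of matrices is denoted by $\star$.

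\begin{definition}[Succinct triangle]\label{def:succinct}
A \emph{program} $\Pi$ of size $s$ on $[0\dd U)^2$ is a sequence of at most $s$ \emph{layers} $B_1,\ldots,B_\ell$. Each layer is a matrix with rows and columns indexed by the \emph{states} $[0\dd s)$ and entries in $[0\dd W]\cup\{\infty\}$. Each layer depends on just one of the two arguments $x,y$, and is given by a table of $U$ matrices. The value $\Pi(x,y)$ is the $(0,0)$ entry of $B_1\star\cdots\star B_\ell$. In \ST, we are given three programs and must compute
\[
\min_{x,y,u\in[0\dd U)}\ \Pi_1(x,y)+\Pi_2(x,u)+\Pi_3(u,y).
\]
\end{definition}

\begin{theorem}\label{thm:main}
\ST{} with parameters $U\ge4$, $s\ge 2$, and $W\ge1$ reduces deterministically, in $U\cdot(s\log(UW))^{O(1)}$ time, to one instance of \MWT. The polygon has $n$ vertices, where $U\le n\le U\cdot(s\log(UW))^{O(1)}$, and its coordinates have absolute value $(nW)^{O(1)}$. All hidden constants are absolute.
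\end{theorem}

\begin{corollary}\label{cor:main}
Suppose that \MWT{} can be solved in $O(n^c)$ time, where $1\le c\le3$. Then:
\begin{enumerate}[label=(\alph*)]
\item For every fixed $k$, the minimum weight of a $3k$-clique in an $N$-node graph with polynomially bounded non-negative integer edge weights can be computed in $O(N^{ck+C})$ time, where $C$ is an absolute constant.
\item Orthogonal Vectors on two sets of $U$ vectors in $\{0,1\}^d$ can be solved in $U^c(d\log U)^{O(1)}$ time.
\item Satisfiability of nondeterministic branching programs, and hence of De Morgan formulas, of size $s$ on $\nu$ variables can be decided in $2^{c\nu/2}(s\nu)^{O(1)}$ time.
\end{enumerate}
\end{corollary}

Our reduction uses only table lookups and integer arithmetic. By~(a), an $O(n^{3-\eps})$-time algorithm for \MWT{} that is combinatorial, in the customary informal sense of avoiding fast matrix multiplication, would give a combinatorial $O(N^{(1-\eps/4)k})$-time algorithm for $k$-clique for all large $k$. The combinatorial $k$-clique hypothesis~\cite{ABV15} asserts that there is none. Under this hypothesis, no geometric pruning rule in the style of Knuth and Yao lowers the exponent of Eq.~\eqref{eq:dp}. Parts~(b) and~(c) concern algorithms of every kind: for $c<2$, they give running times that, to our knowledge, have not been achieved.

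Part~(a) also has a form that involves no hypothesis. Let $e_{\mathrm{MWT}}$, $e_\star$, and $e_k$ be the infima of the achievable exponents for \MWT, the $(\min,+)$ product, and minimum-weight $k$-clique, respectively.

\begin{corollary}\label{cor:sandwich}
We have $\limsup_{k\to\infty} e_{3k}/k\ \le\ e_{\mathrm{MWT}}\ \le\ e_\star$.
\end{corollary}

The standard algorithm for minimum-weight $3k$-clique is a single $(\min,+)$ product~\cite{NP85,AVW26}, and it gives $e_{3k}\le k\,e_\star$. Thus, either $e_{\mathrm{MWT}}=e_\star$, or that algorithm can be improved by a polynomial factor for all large $k$. We do not prove the equality itself, nor any unconditional lower bound. All our reductions apply as they stand to simple polygons and to point sets in convex position.

\subsection{Technical Overview and Organization.}

\subsubsection*{Flat polygons.}
If the vertices are almost collinear, then the length of an edge is essentially its horizontal extent, and triangulating the polygon amounts to building an optimal alphabetic tree. In Section~\ref{sec:line}, we space the vertices so that the optimal trees have a simple description. Each of them selects one vertex, called a \emph{hub}, from each of $2^D-1$ short \emph{windows}, and it joins the hubs by recursive bisection (Figure~\ref{fig:dyadic}). The offset $a_z$ of the $z$th hub within its window can be chosen arbitrarily in $[-R\dd R]$. These offsets serve as our variables.

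\subsubsection*{Linear equations from curvature.}
In Section~\ref{sec:polygon}, we bend the line slightly, so that curvature breaks the ties. An edge between two hubs then contributes a positive multiple of the product of their offsets. By moving the vertices of a window outwards, we can add a function of a single offset. We color the triangles between hubs alternately, so that each edge between hubs lies in exactly one shaded triangle. For a shaded triangle with ends $p,q$ and apex $z$, we complete its three products to a multiple of $(a_z+2a_p+2a_q)^2$. This enforces a linear equation. Enough convexity remains to charge an arbitrary small cost for each value of each variable. We call the resulting optimization problem \DL.

\subsubsection*{Computing with two registers.}
In Section~\ref{sec:labeling}, we reduce \ST{} to \DL. Everything below an edge of Figure~\ref{fig:dyadic} depends only on the two labels at its ends, and each shaded triangle replaces one of them by a combination of both. The difficulty is to pass both labels intact to two different subproblems. This turns out to require doubling a label. We guess the doubled label and verify it modulo small primes, which is possible because the linear maps involved are invertible modulo odd numbers. We then evaluate a program by halving it recursively, as in Savitch's theorem~\cite{Sav70}.

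Section~\ref{sec:proofs} derives Theorem~\ref{thm:main} and its corollaries, and Section~\ref{sec:upper} recalls the upper bound.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=2.8]
\foreach \i in {0,...,8} {\coordinate (v\i) at ({180+22.5*\i}:1);}
\foreach \a/\b/\c in {0/4/8,0/1/2,2/3/4,4/5/6,6/7/8} {\draw[fill=gray!30] (v\a)--(v\b)--(v\c)--cycle;}
\foreach \i in {0,...,8} {\fill (v\i) circle (0.4pt); \node at ({180+22.5*\i}:1.1) {$\i$};}
\end{tikzpicture}
\caption{The edges between hubs for $D=3$, with the curvature exaggerated. Positions $1,3,4,5,7$ are tied and their triangles are shaded. Positions $2$ and $6$ are free.}
\label{fig:dyadic}
\end{figure}

\section{Dyadic Labelings}\label{sec:labeling}
In this section, we define the intermediate problem and reduce \ST{} to it. No geometry is involved.

\subsection{Definitions and composition rules.}
For a positive integer $z$, let $\|z\|$ be the largest power of two that divides $z$.

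\begin{definition}[Labelings]
A \emph{labeling of height $h$} is a sequence of integers $a_0,\ldots,a_{2^h}$. A position $z\in(0\dd2^h)$ is \emph{tied} if $\|z\|\in\{1,4,16,\ldots\}$, and \emph{free} otherwise. The \emph{defect} of a tied position $z$ is
\[\delta_z=a_z+2a_{z-\|z\|}+2a_{z+\|z\|}.\]
The labeling is \emph{valid} if all defects are zero.
\end{definition}

\begin{definition}[\DL]
The input consists of an odd integer $D\ge1$, a power of two $R$, and tables $f_z:[-R\dd R]\to\Z_{\ge0}$ for $z\in(0\dd2^D)$. The output $\OPT$ is the minimum of $\sum_z f_z(a_z)$ over valid labelings of height $D$ with $a_0=a_{2^D}=0$ and all labels in $[-R\dd R]$. We write $M=1+\sum_z\max f_z$.
\end{definition}

The all-zero labeling is valid, so $\OPT<M$. We assemble instances from the following pieces.

\begin{definition}[Gadgets]
A \emph{gadget of height $h$} consists of functions $f_z:\Z\to\Z_{\ge0}\cup\{\infty\}$ for $z\in(0\dd2^h)$. It \emph{computes} the function that maps $(a,b)$ to the minimum of $\sum_zf_z(a_z)$ over valid labelings with $a_0=a$ and $a_{2^h}=b$. It has \emph{radius} $\rho$ if $f_z(m)=\infty$ whenever $z$ is free and $|m|>\rho$. It is \emph{even} or \emph{odd} according to the parity of $h$.
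\end{definition}

We denote a gadget and its function by the same letter, using $G$ for even gadgets and $H$ for odd ones. The zero function is computed by gadgets of heights $0$ and $1$. Reversing the order of the positions yields the \emph{mirror image} of a gadget, which swaps the two arguments.

\begin{lemma}\label{lem:rules}
Let $f:\Z\to\Z_{\ge0}\cup\{\infty\}$.
\begin{description}
\item[Tied rule.] For even gadgets $G_1,G_2$, some odd gadget computes $f(m)+G_1(a,m)+G_2(m,b)$, where $m=-2a-2b$.
\item[Free rule.] For odd gadgets $H_1,H_2$, some even gadget computes $\min_{m\in\Z}\bigl(f(m)+H_1(a,m)+H_2(m,b)\bigr)$.
\end{description}
The new height is one more than the larger of the two given heights. If both given gadgets have radius $\rho$, then so does the new one, provided in the free rule that $f$ is infinite outside $[-\rho\dd\rho]$.
\end{lemma}
\begin{proof}
The height of a gadget can be raised by two without changing its function or radius. To do so, move each position $z$ to $4z$, which preserves its type and its equation. Allow only the label $0$, at no cost, at the new free positions $4z+2$, and assign cost zero to all labels at the odd positions, which are tied. We may therefore assume that both gadgets have the same height $h$. Concatenate them and assign $f$ to the shared position $2^h$. This position is tied exactly when $h$ is even, and all other positions keep their types and equations.
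\end{proof}

In particular, the tied rule with $G_1=G_2=0$ shows that, for every $\varphi:\Z\to\Z_{\ge0}\cup\{\infty\}$, a gadget of height $1$ computes $\varphi(a+b)$.

\subsection{Basic gadgets.}
Throughout this subsection, all costs belong to $\Z_{\ge0}\cup\{\infty\}$ and $V\ge4$ is an integer.

\begin{lemma}[Short messages]\label{lem:rank}
For cost functions $\alpha,\beta$ on $[-V\dd V]\times[0\dd r)$, there is an even gadget $G$ of height $2$ and radius $3Vr$ such that, for $a,b\in[-V\dd V]$,
\[G(a,b)=\min_{j\in[0\dd r)}\bigl(\alpha(a,j)+\beta(b,j)\bigr).\]
\end{lemma}
\begin{proof}
An integer has at most one representation $a+(2V+1)j$ with $|a|\le V$. Hence we may define $\varphi_1(a+(2V+1)j)=\alpha(a,j)$ and $\varphi_2(b+(2V+1)j)=\beta(b,j)$, with the value $\infty$ elsewhere. Apply the free rule to $\varphi_1(a+m)$ and $\varphi_2(m+b)$, with $f$ equal to $0$ on $\{(2V+1)j:j\in[0\dd r)\}$ and to $\infty$ elsewhere.
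\end{proof}

\begin{lemma}[Periodic sums]\label{lem:periodic}
Let $K=2^d$ and let $g_1,\ldots,g_K$ be cost functions on $\Z^2$. Suppose that $g_i$ depends only on the residues of its arguments modulo an odd number $q_i\le q$. Then an odd gadget of height $2d+3$ and radius $12K^2Vq$ agrees with $\sum_ig_i$ on $[-V\dd V]^2$.
\end{lemma}
\begin{proof}
We first show, by induction on $d$, that an \emph{even} gadget of height $2d+2$ and radius $3K^2Vq$ has this property. For $d=0$, use Lemma~\ref{lem:rank} with $r=q_1$, where $\beta(b,j)=g_1(j,b)$, and $\alpha(a,j)$ is $0$ if $a\equiv j\pmod{q_1}$ and $\infty$ otherwise.

For $d\ge1$, define functions $g_i'$, periodic modulo $q_i$, by
\[
g_i'(-a,\,2a-2b)=g_i(a,b)\quad\text{for }i\le K/2,\qquad
g_i'(2a-2b,\,b)=g_i(a,b)\quad\text{for }i>K/2.
\]
Both substitutions have determinant $2$, so they permute $(\Z/q_i\Z)^2$ and the functions $g'_i$ are well defined. By induction, there are even gadgets $G_1$ and $G_2$ that agree on $[-4V\dd4V]^2$ with $\sum_{i\le K/2}g'_i$ and $\sum_{i>K/2}g'_i$, respectively. The tied rule with $f=0$ gives an odd gadget $H$ such that, for $a,b\in[-V\dd V]$,
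\[H(-a,b)=G_1(-a,2a-2b)+G_2(2a-2b,b)=\textstyle\sum_ig_i(a,b).\]
To compute $H(-a,b)$, apply the free rule to the height-$1$ gadget that forces $a+m=0$ and to $H(m,b)$, allowing all $m\in[-V\dd V]$ at no cost. This completes the induction.

Finally, define $g_i''(a,-2a-2b)=g_i(a,b)$ in the same manner. Take an even gadget for $\sum_ig_i''$ on $[-4V\dd4V]^2$, and apply the tied rule to it and the zero gadget.
\end{proof}

We now view a label as a value $x$ together with a short \emph{tag} $\sigma$. The next lemma rescales a label and rewrites its tag while preserving its value.

\begin{lemma}[Copying]\label{lem:copy}
Let $S$ be an odd positive integer, let $\lambda,\lambda'\in\{1,2,4\}$, and let $\Gamma\subseteq[0\dd S)^2$. For every odd gadget $H$ of height $h$ and radius $\rho$, there is an even gadget $G$ such that
\[
G\bigl(\lambda(Sx+\sigma),b\bigr)=\min_{\sigma':(\sigma,\sigma')\in\Gamma}H\bigl(\lambda'(Sx+\sigma'),b\bigr)
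\]
for all $x\in[0\dd V)$, $\sigma\in[0\dd S)$, and $b\in\Z$. Its height is $1+\max\{h,O(\log\log V)\}$ and its radius is $\max\{\rho,VS^2(\log V)^{O(1)}\}$.
\end{lemma}
\begin{proof}
Let $K$ be the least power of two with $K\ge\log_2V$, and let $\pi_1,\ldots,\pi_K$ be the first $K$ odd primes. They are bounded by $K^{O(1)}$, and their product is at least $V$. Since $\lambda$ and $\lambda'$ are invertible modulo $S\pi_i$, any integers $a,m$ can be written uniquely as
\[a\equiv\lambda(Sx_i+\sigma_i),\qquad m\equiv\lambda'(Sx'_i+\sigma'_i)\pmod{S\pi_i},\]
with $x_i,x_i'\in[0\dd\pi_i)$ and $\sigma_i,\sigma_i'\in[0\dd S)$. Let $g_i(a,m)$ be $0$ if $x_i=x_i'$ and $(\sigma_i,\sigma_i')\in\Gamma$, and $\infty$ otherwise.

Suppose that $a=\lambda(Sx+\sigma)$ and $m=\lambda'(Sx'+\sigma')$, with $x,x'\in[0\dd V)$ and $\sigma,\sigma'\in[0\dd S)$. By the Chinese remainder theorem, $\sum_ig_i(a,m)$ is $0$ if $x=x'$ and $(\sigma,\sigma')\in\Gamma$, and it is $\infty$ otherwise. Lemma~\ref{lem:periodic} provides an odd gadget for this sum on $[-4SV\dd4SV]^2$. Apply the free rule to this gadget and $H$, with $f$ equal to $0$ on $\lambda'\cdot[0\dd SV)$ and to $\infty$ elsewhere.
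\end{proof}

\begin{lemma}[Addition]\label{lem:add}
For even gadgets $G_1,G_2$ of height at most $h$ and radius $\rho$, there is an odd gadget $H$ such that
\[H(a,b)=G_1(2a,4b)+G_2(4a,2b)\qquad\text{for }a,b\in[0\dd V).\]
Its height is at most $3+\max\{h,O(\log\log V)\}$ and its radius is $\max\{\rho,V(\log V)^{O(1)}\}$.
\end{lemma}
\begin{proof}
The tied rule, applied to $G_1$ and the zero gadget, gives an odd gadget for $G_1(a,-2a-2m)$ as a function of $(a,m)$. We double its first argument using Lemma~\ref{lem:copy} with $S=1$, $\lambda=1$, $\lambda'=2$, and $\Gamma=\{(0,0)\}$. The result is an even gadget $G_1'$ with
\[G_1'(a,m)=G_1(2a,-4a-2m)\qquad\text{for }a\in[0\dd V),\ m\in\Z.\]
The mirror image of this construction gives $G_2'(m,b)=G_2(-4b-2m,2b)$ for $b\in[0\dd V)$. For $m=-2a-2b$, these two values are $G_1(2a,4b)$ and $G_2(4a,2b)$. One more application of the tied rule finishes the proof.
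\end{proof}

\subsection{Evaluating programs.}
Consider an instance of \ST. By adding unused states and identity layers, we may assume that the number $s$ of states is odd and that the number $\ell$ of layers is a power of two with $\ell\le2s$. Let $S=s^3$. We identify a tag $\sigma\in[0\dd S)$ with its triple $(\sigma_1,\sigma_2,\sigma_3)$ of base-$s$ digits.

\begin{lemma}\label{lem:program}
For every program $\Pi$, every $\lambda\in\{1,2,4\}$, and every $\mu\in[1\dd16S]$, there is an even gadget $G$ of height $O(\log s+\log\log U)$ and radius $U(s\log U)^{O(1)}$ such that $G(\lambda Sx,\mu y)=\Pi(x,y)$ for $x,y\in[0\dd U)$.
\end{lemma}
\begin{proof}
Let $I$ be a range of consecutive layers whose length is a power of two, and let $B_I(x,y)$ be the $(\min,+)$ product of these layers. For all $\lambda\in\{1,2,4\}$, $\mu\ge1$, and $i,j\in\{1,2,3\}$, we construct an even gadget with
\begin{equation}\label{eq:program}
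G\bigl(\lambda(Sx+\sigma),\mu y\bigr)=B_I(x,y)[\sigma_i,\sigma_j]\qquad\text{for }x,y\in[0\dd U),\ \sigma\in[0\dd S).
\end{equation}
The lemma follows by letting $I$ contain all layers and setting $\sigma=0$.

If $I$ is a single layer, we use Lemma~\ref{lem:rank} with $r=S$. The function $\alpha$ forces the message to equal $\sigma$. The matrix entry is charged by $\alpha$ if the layer depends on $x$, and by $\beta$ if it depends on $y$.

Otherwise, split $I$ into halves $I_1,I_2$. Construct $G_1$ for $I_1$ with parameters $(\lambda,\mu,i,j)$ replaced by $(2,4\mu,1,2)$, and $G_2$ for $I_2$ with parameters $(4,2\mu,2,3)$. Lemma~\ref{lem:add} gives an odd gadget with
\[
H(Sx+\sigma',\mu y)=B_{I_1}(x,y)[\sigma'_1,\sigma'_2]+B_{I_2}(x,y)[\sigma'_2,\sigma'_3].
\]
Apply Lemma~\ref{lem:copy} with $V=U$, $\lambda'=1$, and $\Gamma=\{(\sigma,\sigma'):\sigma_1'=\sigma_i,\ \sigma_3'=\sigma_j\}$. This minimizes over $\sigma_2'$ and establishes Eq.~\eqref{eq:program}.

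The recursion has depth $\log_2\ell$, so $\mu$ never exceeds $16S\ell^2$, and every lemma is invoked with $V\le Us^{O(1)}$. The auxiliary gadgets thus have height $O(\log\log(sU))$ and radius $U(s\log U)^{O(1)}$. Each level of the recursion adds at most $4$ to the largest height so far, and radii combine by taking maxima.
\end{proof}

\begin{proposition}\label{prop:labeling}
\ST{} reduces, in $U(s\log U)^{O(1)}$ time, to one instance of \DL{} with $2^D=(s\log U)^{O(1)}$, $Us\le R\le U(s\log U)^{O(1)}$, and $M=O(2^DsW)$.
\end{proposition}
\begin{proof}
All identities below hold for $x,y,u\in[0\dd U)$. Lemma~\ref{lem:program} provides even gadgets with
\[
G_1(4Sx,2y)=\Pi_1(x,y),\qquad G_2(4Sx,4Su)=\Pi_2(x,u),\qquad G_3(2Su,16y)=\Pi_3(u,y).
\]
Lemma~\ref{lem:add}, with the zero gadget as the second summand, turns the last two into odd gadgets with $H_2(2Sx,Su)=\Pi_2(x,u)$ and $H_3(Su,4y)=\Pi_3(u,y)$. The free rule, with $m$ restricted to $S\cdot[0\dd U)$, then gives
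\[G_4(2Sx,4y)=\min_u\bigl(\Pi_2(x,u)+\Pi_3(u,y)\bigr).\]
Applying Lemma~\ref{lem:add} to $G_4$ and $G_1$, we obtain an odd gadget with
\[H(Sx,y)=\Pi_1(x,y)+\min_u\bigl(\Pi_2(x,u)+\Pi_3(u,y)\bigr).\]
Four more steps, each with a zero gadget on one side, minimize over $y$ and $x$. The free rule gives $G_5(a,b)=\min_yH(a,y)$, which ignores $b$. The tied rule gives an odd gadget $H_5$ with the same function. The free rule gives the constant function $G_6(a,b)=\min_xH_5(Sx,b)$. The tied rule gives an odd gadget with the same constant value, which is the answer to \ST.

This gadget has odd height $D=O(\log s+\log\log U)$ and some radius $\rho$ with $Us\le\rho\le U(s\log U)^{O(1)}$. Consider a valid labeling of finite cost with $a_0=a_{2^D}=0$. Its free labels have absolute value at most $\rho$. Each tied label $a_z$ is at most four times as large, in absolute value, as one of the labels $a_{z\pm\|z\|}$. Induction on decreasing $\|z\|$ therefore bounds all labels by $4^D\rho$. Let $R$ be the least power of two with $R\ge4^D\rho$.

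We restrict each $f_z$ to $[-R\dd R]$ and replace all values above $3sW$ by $3sW+1$. A finite answer to \ST{} is at most $3sW$, and it then equals $\OPT$. If the answer is infinite, then $\OPT>3sW$. There are fewer than $2^D(2R+1)$ table entries, and the formulas above evaluate each in $(s\log U)^{O(1)}$ time.
\end{proof}

\section{Triangulations of a Flat Polygon}\label{sec:line}
In this section, we choose the positions of the vertices along a line and describe the triangulations that are optimal when the polygon is flat. Fix an instance of \DL. Let $w=12R$, and let $J$ be the least integer with $J\ge2$ and
\begin{equation}\label{eq:J}
2^{J+1}w\ \ge\ 30\,M w^4\cdot2^D(6R+2J+1).
\end{equation}
Set $L=2^{J+1}w$ and $\Lambda=2^DL$. Then $J=O(D+\log(RM))$ and $\Lambda=(2^DRM)^{O(1)}$. Moreover, $w$, $L$, and $\Lambda$ are all three times a power of two.

\begin{definition}[Windows and steps]
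Let $c_z=zL$ for $z\in[0\dd2^D]$. For $z\in(0\dd2^D)$, the $z$th \emph{window} is $\{c_z+4a:a\in[-3R\dd3R]\}$, which extends from $c_z-w$ to $c_z+w$. The set $\V$ of \emph{vertices} consists of $0$, $\Lambda$, the windows, and the numbers $c_z\pm2^jw$ for $z\in(0\dd2^D)$ and $j\in[1\dd J]$. A \emph{step} is a pair of consecutive vertices. It is \emph{short} if it lies within a window, and \emph{long} otherwise.
\end{definition}

Let $n=|\V|$, so that $\max\{2^D,R\}\le n\le2^D(6R+2J+1)$. A \emph{dyadic interval} is an interval obtained from $[0,\Lambda]$ by repeated halving. Short steps have length $4$. Each long step is a dyadic interval whose length is a multiple of $w$. The first and the last step are long and have length $L/2$.

Consider any convex polygon whose vertices are indexed by $\V$ in order. The \emph{span} of an edge $(t,t')$ with $t<t'$ is $t'-t$. A triangulation corresponds to a full binary tree whose root is the edge $(0,\Lambda)$ and whose leaves are the steps: the children of an edge are the other two sides of the triangle below it. Assign the interval $[0,\Lambda]$ to the root, and assign the two halves of each node's interval to its children. The interval assigned to a step is its \emph{slot}. This gives a bijection between triangulations and partitions of $[0,\Lambda]$ into $n-1$ dyadic intervals.

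The \emph{address} of a vertex is the common endpoint of the slots of its two steps; the vertices $0$ and $\Lambda$ are their own addresses. Two vertices are joined by an edge exactly when their addresses are the endpoints of a dyadic interval.

\begin{definition}[Tight triangulations]
A triangulation is \emph{tight} if the slot of each short step has length $3$ or $6$, and the slot of each long step has the same length as the step.
\end{definition}

The next proof is the standard multiplier argument for Kraft's equality.

\begin{lemma}\label{lem:span}
There is a number $Z$, computable in $O(n)$ time, such that the spans of the edges sum to $Z$ in every tight triangulation, and to at least $Z+2$ in every other triangulation.
\end{lemma}
\begin{proof}
A step of length $\ell$ with a slot of length $\sigma$ lies below $\log_2(2\Lambda/\sigma)$ edges, counting itself. The slot lengths sum to $\Lambda$. Hence the total span equals $-\frac43\Lambda+\sum\phi_\ell(\sigma)$, where the sum is over the steps and
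\[\phi_\ell(\sigma)=\ell\log_2(2\Lambda/\sigma)+\tfrac43\sigma.\]
Here $\sigma$ ranges over numbers $3\cdot2^j$ with $j\in\Z$. The difference $\phi_\ell(2\sigma)-\phi_\ell(\sigma)=\frac43\sigma-\ell$ increases with $\sigma$. For a short step, it equals $-2$, $0$, and $4$ at $\sigma=\frac32$, $3$, and $6$, respectively. For a long step, it equals $-\ell/3$ at $\sigma=\ell/2$ and $\ell/3$ at $\sigma=\ell$, where $\ell/3\ge4$. Thus each term is minimized exactly at the slot lengths permitted in a tight triangulation, and any other length adds at least $2$.
\end{proof}

\begin{lemma}\label{lem:hubs}
In a tight triangulation, each long step coincides with its slot. For each $z\in(0\dd2^D)$, some vertex $c_z+4a_z$ with $|a_z|\le R$ has address $c_z$. Conversely, every choice of $a_1,\ldots,a_{2^D-1}\in[-R\dd R]$ arises from a tight triangulation.
\end{lemma}
\begin{proof}
The slots of long steps have their endpoints in $w\Z$. Each window lies between two long steps, so the total length of its slots is a multiple of $w$. A window has $6R$ steps, so this total is at least $18R>w$, and hence at least $2w$. The slots and the steps have the same overall length $\Lambda$, which forces the total to be exactly $2w$ in every window. The first claim follows.

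The number $c_z$ is a multiple of $6$, so it is not interior to a dyadic interval of length $3$ or $6$. It is therefore the address of a vertex $c_z+4a_z$. The interval $[c_z-w,c_z]$ has length $12R$ and contains $3R+a_z$ slots, so $2R\le3R+a_z\le4R$.

For the converse, fill $[c_z-w,c_z]$ with $R-a_z$ slots of length $6$ followed by $2R+2a_z$ slots of length $3$. Fill $[c_z,c_z+w]$ with $R+a_z$ slots of length $6$ followed by $2R-2a_z$ slots of length $3$. All these slots are dyadic intervals, and there are $6R$ of them.
\end{proof}

We call the vertex with address $c_z$ the $z$th \emph{hub}. Together with $a_0=a_{2^D}=0$, the offsets $a_z$ form the \emph{labeling of the triangulation}, which need not be valid. The \emph{nominal length} of an edge is the difference between the addresses of its ends.

\begin{lemma}\label{lem:edges}
The edges of a tight triangulation are:
\begin{enumerate}[label=(\roman*)]
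\item the \emph{main edges}, which join hubs $p$ and $q$ whenever $[c_p,c_q]$ is a dyadic interval;
\item the \emph{spokes}, which join hub $z$ to the vertices $c_z\pm2^jw$, for $z\in(0\dd2^D)$ and $j\in[1\dd J]$;
\item the long steps;
\item \emph{local edges}, each of which has both ends in one window.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hubs}, the edges of types (i)--(iii) are present, and the main edges account for all dyadic intervals of length at least $L$. Any shorter dyadic interval lies within the first step, within the last step, or within $[c_z-L/2,c_z]$ or $[c_z,c_z+L/2]$ for some $z\in(0\dd2^D)$. In the last two cases, it lies within $[c_z-w,c_z+w]$, or it has endpoints $c_z$ and $c_z\pm2^jw$ with $j\in[1\dd J]$, or it lies within a long step. An interval within a long step corresponds to an edge only if it equals that step.
\end{proof}

\section{Bending the Polygon}\label{sec:polygon}
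In this section, we place the vertices in the plane so that the weight of a tight triangulation reflects the cost of its labeling.

\subsection{The construction.}
Fix $z\in(0\dd2^D)$. On each side of hub $z$, the main edges have nominal lengths $L,2L,\ldots,\|z\|L$, and the spokes have nominal lengths $2w,4w,\ldots,L/2$. The sum of these lengths over both sides is
\[\Phi_z=4\|z\|L-4w,\qquad\text{so that}\qquad 2L\le\Phi_z\le2\Lambda.\]

For each tied position $v$, the hubs $v-\|v\|$, $v$, and $v+\|v\|$ span a \emph{tied triangle} with \emph{apex} $v$ and two \emph{ends}. With $\ell_v=\|v\|L$, its sides are main edges of nominal lengths $\ell_v$, $\ell_v$, and $2\ell_v$. Every main edge belongs to exactly one tied triangle. Indeed, if its nominal length is $2^iL$, then it is a short side of one when $i$ is even, and the long side of one when $i$ is odd. Here we use that $D$ is odd.

Let $\Psi_z$ be the sum, over the tied triangles containing hub $z$, of $\ell_v/4$ if $z$ is the apex and $\ell_v$ if $z$ is an end. In these two cases, the sides of the triangle contribute $2\ell_v$ and $3\ell_v$ to $\Phi_z$, respectively. Hence $\Psi_z\le\Phi_z/3$, and
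\[\gamma_z:=\frac12+\frac{\Psi_z}{\Phi_z}\in\Bigl[\frac12,\frac56\Bigr].\]

Extend $f_z$ by zero outside $[-R\dd R]$. We define a displacement $\eta:\V\to\mathbb{Q}$ that vanishes outside the windows, and on the $z$th window is given by
\begin{equation}\label{eq:eta}
\eta(c_z+4a)=\gamma_z(4a)^2+\frac{L\,f_z(a)}{M\Phi_z},\quad\text{rounded up to a multiple of }1/\Lambda.
\end{equation}
Thus $\eta(c_z+\tau)-\gamma_z\tau^2\in[0,1]$ on the window, and $0\le\eta\le w^2$ everywhere because $w\ge12$.

Let $E=\Lambda^6$. The polygon $P$ has, for each $t\in\V$, the vertex
\[
p(t)=\bigl(E^2t+\xi(t),\ E\,\upsilon(t)\bigr),\qquad\text{where}\quad\xi(t)=-\tfrac23t^3+2t\,\eta(t),\quad\upsilon(t)=t^2-\eta(t).
\]
Since $w\le\Lambda/8$, any two values of $\xi$ differ by at most $\Lambda^3=\sqrt E$, and so do any two values of $\upsilon$. The scaled polygon $\Lambda P$ has integer coordinates of absolute value $O(\Lambda^{14})$.

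\begin{lemma}\label{lem:convex}
The points $p(t)$, in increasing order of $t$, form a strictly convex polygon.
\end{lemma}
\begin{proof}
We first show that the slope of the polygonal chain through the points $(t,\upsilon(t))$ increases by at least $5/6$ at every inner vertex. This is clear if the vertex and its two neighbors lie outside the windows, since they then lie on the parabola $t^2$. Near the $z$th window, write $t=c_z+\tau$. Up to a linear function, $\upsilon$ equals $\tau^2-\eta$.

At an inner vertex of the window, the second difference of $\upsilon$ is at least $32(1-\gamma_z)-2\ge10/3$, so the slope increases by at least $5/6$. The three steps that end at $\tau=w$, $2w$, and $4w$ have slopes
\[
\text{at most }(1-\gamma_z)(2w-4)+\tfrac14\le w,\qquad 3w+\frac{\eta(c_z+w)}{w}\in[3w,4w],\qquad\text{and}\qquad 6w,
\]
respectively. This handles $\tau\in\{w,2w\}$, and the left side of the window is symmetric.

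Steps have length at least $4$, so the first coordinate of $p(t)$ is increasing. For two consecutive steps, the determinant of the corresponding vectors of $P$ is at least $E^3\cdot16\cdot\frac56-2E\cdot E>0$. The chain is therefore $x$-monotone and turns strictly left at every inner vertex.
\end{proof}

\subsection{Edge lengths.}
For vertices $t<t'$, define
\[
Q(t,t')=-\frac{(t'-t)^3}{6}+(t'-t)\bigl(\eta(t)+\eta(t')\bigr)+\frac{(\eta(t')-\eta(t))^2}{2(t'-t)}.
\]

\begin{lemma}\label{lem:length}
The distance $|p(t)p(t')|$ differs from $E^2(t'-t)+Q(t,t')$ by at most $1$. Moreover, $|Q(t,t')|\le E-1$.
\end{lemma}
\begin{proof}
Let $\Delta$ denote the change of a quantity from $t$ to $t'$. Since $\Delta\upsilon=(t+t')\Delta t-\Delta\eta$, the identities
\begin{align*}
\tfrac12(t+t')^2\Delta t&=\tfrac23\Delta(t^3)-\tfrac16(\Delta t)^3,\\
-(t+t')\Delta\eta&=-2\Delta(t\eta)+\Delta t\,\bigl(\eta(t)+\eta(t')\bigr)
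\end{align*}
yield
\[Q(t,t')=\Delta\xi+\frac{(\Delta\upsilon)^2}{2\Delta t}.\]
In particular, $|Q|\le\sqrt E+E/8\le E-1$.

The two points differ by the vector $(X,Y)$ with $X=E^2\Delta t+\Delta\xi\ge3E^2$ and $|Y|=E|\Delta\upsilon|\le E^{3/2}$. We have
\[
\Bigl|\sqrt{X^2+Y^2}-X-\frac{Y^2}{2X}\Bigr|\le\frac{Y^4}{8X^3}\le\frac1{216},\qquad
\Bigl|\frac{Y^2}{2X}-\frac{(\Delta\upsilon)^2}{2\Delta t}\Bigr|=\frac{(\Delta\upsilon)^2|\Delta\xi|}{2X\Delta t}\le\frac1{24}.
\]
Adding the two estimates proves the lemma.
\end{proof}

\begin{corollary}\label{cor:tight}
Every minimum-weight triangulation of $P$ is tight.
\end{corollary}
\begin{proof}
A triangulation has $2n-3$ edges, so its weight is within $2nE$ of $E^2$ times its total span. Tight triangulations exist by Lemma~\ref{lem:hubs}. By Lemma~\ref{lem:span}, any other triangulation is heavier than each of them by at least $2E^2-4nE$, which is positive because $n\le\Lambda$.
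\end{proof}

\subsection{The weight of a tight triangulation.}
For a labeling $a$, valid or not, define
\[\operatorname{cost}(a)=\sum_{z\in(0\dd2^D)}f_z(a_z)+4M\sum_{v\text{ tied}}\|v\|\,\delta_v^2.\]

\begin{lemma}\label{lem:weight}
There is a rational number $C_0$, computable in $O(n)$ time, such that the weight of every tight triangulation with labeling $a$ differs from $C_0+\frac LM\operatorname{cost}(a)$ by at most $\frac{L}{10M}$.
\end{lemma}
\begin{proof}
We sum the estimate of Lemma~\ref{lem:length} over the edges listed in Lemma~\ref{lem:edges}. The terms $E^2(t'-t)$ add up to $E^2Z$. The long steps contribute the same values $Q$ to every triangulation. A local edge has span between $4$ and $2w$, so it satisfies $|Q|\le\frac{16}3w^3+\frac18w^4\le w^4-1$.

Consider a main edge or a spoke of nominal length $\ell$. Let $\tau$ and $\tau'$ be the differences between its left and right ends and their addresses, and let $\eta$ and $\eta'$ be the displacements of these ends. We have $\tau=4a_z$ at hub $z$. Both $\tau$ and $\eta$ vanish at the far end of a spoke and at the vertices $0$ and $\Lambda$. The span of the edge is $\ell+d$, where $d=\tau'-\tau$ and $|d|\le w$. Expanding $Q$ gives
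\begin{equation}\label{eq:expand}
Q=-\frac{\ell^3}6-\frac{\ell^2}2(\tau'-\tau)+\ell\,\tau\tau'+\ell\Bigl(\eta-\frac{\tau^2}2\Bigr)+\ell\Bigl(\eta'-\frac{\tau'^2}2\Bigr)+r,
\end{equation}
where
\[
|r|=\Bigl|-\frac{d^3}6+d(\eta+\eta')+\frac{(\eta'-\eta)^2}{2(\ell+d)}\Bigr|\le\frac{13}6w^3+\frac18w^4\le w^4-1.
\]

We now sum Eq.~\eqref{eq:expand} over all main edges and spokes. Write $\tau_z=4a_z$ and $\eta_z=\eta(c_z+\tau_z)$. The terms $-\ell^3/6$ sum to a constant. The linear terms cancel, because each hub $z\in(0\dd2^D)$ has the same nominal lengths on its left as on its right. The terms involving a single end sum to $\sum_z\Phi_z(\eta_z-\tau_z^2/2)$.

The products $\ell\tau\tau'$ vanish on spokes, and we group the remaining ones by tied triangles. A triangle with apex $v$ and ends $p,q$ contributes
\[
\ell_v(\tau_p\tau_v+\tau_v\tau_q+2\tau_p\tau_q)=\frac{\ell_v}4(\tau_v+2\tau_p+2\tau_q)^2-\frac{\ell_v}4\tau_v^2-\ell_v\tau_p^2-\ell_v\tau_q^2.
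\]
The first term on the right equals $4L\|v\|\delta_v^2$. Over all tied triangles, the other three terms sum to $-\sum_z\Psi_z\tau_z^2$. The terms that depend on hub $z$ alone therefore add up to
\[
\Phi_z\Bigl(\eta_z-\frac{\tau_z^2}2\Bigr)-\Psi_z\tau_z^2=\Phi_z(\eta_z-\gamma_z\tau_z^2).
\]
By Eq.~\eqref{eq:eta}, this equals $\frac LMf_z(a_z)$ up to a rounding error of at most $\Phi_z/\Lambda\le2$.

Let $C_0$ be $E^2Z$, plus the values $Q$ of the long steps, minus $\ell^3/6$ for each main edge and spoke. The weight then differs from $C_0+\frac LM\operatorname{cost}(a)$ by at most $w^4$ per edge plus $2$ per window. This is at most $3nw^4$ in total, which is at most $\frac L{10M}$ by Eq.~\eqref{eq:J}.
\end{proof}

\begin{proposition}\label{prop:polygon}
\DL{} reduces, in $O(n)$ time with words of $O(D+\log(RM))$ bits, to one instance of \MWT{} with $n=O(2^D(R+D+\log M))$ vertices and coordinates of absolute value $(2^DRM)^{O(1)}$.
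\end{proposition}
\begin{proof}
We output $\Lambda P$, which is strictly convex by Lemma~\ref{lem:convex}. An invalid labeling has cost at least $4M>\OPT$, so the minimum of $\operatorname{cost}(a)$ over all labelings with entries in $[-R\dd R]$ and $a_0=a_{2^D}=0$ is $\OPT$. Lemma~\ref{lem:hubs}, Corollary~\ref{cor:tight}, and Lemma~\ref{lem:weight} imply that
\[\Bigl|\frac ML\Bigl(\frac{\mwt(\Lambda P)}\Lambda-C_0\Bigr)-\OPT\Bigr|\le\frac1{10}.\]
Since $L\ge30M$, we recover the integer $\OPT$ by rounding, even if $\mwt(\Lambda P)$ is known only up to an additive error of $1$.
\end{proof}

\section{Consequences}\label{sec:proofs}
In this section, we combine the two reductions and express three standard problems as instances of \ST.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compose Propositions~\ref{prop:labeling} and~\ref{prop:polygon}. The number of vertices and the running time are $U(s\log(UW))^{O(1)}$. Since $n\ge R\ge Us$ and $n\ge2^D$, we have $M=O(n^2W)$, so the coordinates are bounded by $(nW)^{O(1)}$.
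\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In the layers below, all unspecified entries are $\infty$.

(a) Following Ne\v{s}et\v{r}il and Poljak~\cite{NP85}, let $x,y,u$ range over the $U=N^k$ ordered $k$-tuples of nodes. Identify the nodes with states, and give weight $\infty$ to pairs of nodes that are equal or non-adjacent. Two layers add the weight of the pair $(x_i,y_j)$. The first moves from state $0$ to state $x_i$ at no cost. The second moves from each state $v$ to state $0$ at a cost equal to the weight of $(v,y_j)$. A single layer, with only the entry $(0,0)$ specified, adds the total weight inside one tuple. Hence three programs of size $\max\{N,2k^2+2\}$ together add up the weights of all pairs among the $3k$ nodes. Theorem~\ref{thm:main} gives a polygon with $n=O(N^{k+O(1)})$ vertices and polynomially bounded coordinates.

(b) Let $x$ and $y$ index the two sets of vectors, and let $\Pi_2=\Pi_3=0$. For each coordinate $i$, one layer moves from state $0$ to state $x_i$ at no cost. The next layer returns to state $0$, at cost $0$ from state $0$ and at cost $y_i$ from state $1$. The resulting program $\Pi_1$ has size $2d$ and computes the inner product.

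(c) Branching programs were introduced as a source of fine-grained hardness by Abboud et al.~\cite{AHVW16}. A nondeterministic branching program is a directed acyclic graph whose edges are labeled by literals. It accepts an assignment if some path from the source to the sink uses only true literals. Let $x$ and $y$ range over the assignments to the two halves of the variables, so that $U=2^{\lceil\nu/2\rceil}$, and let $\Pi_2=\Pi_3=0$.

The states of $\Pi_1$ are the nodes of the graph, with the source as state $0$. We create one layer per edge, in topological order of the tails. This layer allows staying in any state, and it also allows crossing the edge if its literal is true, all at no cost. A last layer moves from the sink to state $0$ at no cost. Then $\Pi_1(x,y)=0$ exactly when the assignment is accepted. A De Morgan formula with $s$ leaves becomes a branching program with $s$ edges by series and parallel composition.
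\end{proof}

The first inequality of Corollary~\ref{cor:sandwich} follows from part~(a), which gives $e_{3k}\le k\,e_{\mathrm{MWT}}+C$. The second follows from Proposition~\ref{prop:upper} below.

\section{\boldmath The Upper Bound via $(\min,+)$ Products}\label{sec:upper}
In this section, we recall why \MWT{} is no harder than the $(\min,+)$ product. The argument is not new. It is Valiant's recursion~\cite{Val75} in the formulation of Okhotin~\cite{Okh14}; a general $(\min,+)$ version appears in~\cite[Section~4]{FGK22}.

\begin{proposition}\label{prop:upper}
Let $c>2$. If the $(\min,+)$ product of $n\times n$ matrices with polynomially bounded integer entries can be computed in $O(n^c)$ time, then so can \MWT.
\end{proposition}
\begin{proof}
Round all distances down to multiples of $1/(2n)$, in $\tilde O(n^2)$ time. This changes the weight of each triangulation by less than $1$, and scaling makes the distances polynomially bounded integers. Pad the index range to a power of two, representing $\infty$ by a sufficiently large number.

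Let $I$ and $I'$ be ranges of $m$ indices each, with $I$ to the left of $I'$. Suppose that $A$ is known on $I\times I$ and $I'\times I'$. Suppose also that, for each $(i,j)\in I\times I'$, we know the minimum in Eq.~\eqref{eq:dp} restricted to split points strictly between $I$ and $I'$. We compute $A$ on $I\times I'$ as follows. If $m=1$, the entry is immediate. Otherwise, halve both ranges and recurse on $(I_2,I'_1)$, $(I_1,I'_1)$, $(I_2,I'_2)$, and $(I_1,I'_2)$, in this order. Before each call, at most two $(\min,+)$ products of known blocks account for the additional split points in $I_2$ and $I'_1$. The running time satisfies $T(m)=4T(m/2)+O(m^c)$, so $T(m)=O(m^c)$.

To fill the whole table, recurse on the two halves of the index range and then run this procedure on them.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABV15} A.~Abboud, A.~Backurs, and V.~Vassilevska Williams. If the current clique algorithms are optimal, so is Valiant's parser. In \emph{FOCS}, 2015.
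\bibitem{AHVW16} A.~Abboud, T.~D. Hansen, V.~Vassilevska Williams, and R.~Williams. Simulating branching programs with edit distance and friends: or: a polylog shaved is a lower bound made. In \emph{STOC}, 2016.
\bibitem{ATYZ24} J.~Alman, E.~Turok, H.~Yu, and H.~Zhang. Tensor ranks and the fine-grained complexity of dynamic programming. In \emph{ITCS}, 2024. arXiv:2309.04683.
\bibitem{AVW26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem{BE95} M.~Bern and D.~Eppstein. Mesh generation and optimal triangulation. In \emph{Computing in Euclidean Geometry}, 2nd edition. World Scientific, 1995.
\bibitem{BGMW20} K.~Bringmann, P.~Gawrychowski, S.~Mozes, and O.~Weimann. Tree edit distance cannot be computed in strongly subcubic time (unless APSP can). \emph{ACM Trans. Algorithms}, 16(4), 2020.
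\bibitem{CLR90} T.~H. Cormen, C.~E. Leiserson, and R.~L. Rivest. \emph{Introduction to Algorithms}. MIT Press, 1990.
\bibitem{Epp97} D.~Eppstein. Open problems, ICS 280G: Mesh generation for graphics and scientific computation, Problem~2, 1997. \url{https://ics.uci.edu/~eppstein/280g/open.html}.
\bibitem{Fis26} N.~Fischer. The Hyperclique Hypothesis is false. arXiv:2611.03880, 2026.
\bibitem{FGK22} D.~Fried, S.~Golan, T.~Kociumaka, T.~Kopelowitz, E.~Porat, and T.~Starikovskaya. An improved algorithm for the $k$-Dyck edit distance problem. In \emph{SODA}, 2022.
\bibitem{Gil79} P.~D. Gilbert. New results in planar triangulations. Report R-850, Coordinated Science Laboratory, University of Illinois, 1979.
\bibitem{HS82} T.~C. Hu and M.~T. Shing. Computation of matrix chain products, Parts I and II. \emph{SIAM J. Comput.}, 11(2), 1982, and 13(2), 1984.
\bibitem{HT71} T.~C. Hu and A.~C. Tucker. Optimal computer search trees and variable-length alphabetical codes. \emph{SIAM J. Appl. Math.}, 21(4), 1971.
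\bibitem{Kli80} G.~T. Klincsek. Minimal triangulations of polygonal domains. \emph{Ann. Discrete Math.}, 9:121--123, 1980.
\bibitem{Knu71} D.~E. Knuth. Optimum binary search trees. \emph{Acta Informatica}, 1:14--25, 1971.
\bibitem{LK98} C.~Levcopoulos and D.~Krznaric. A linear-time approximation scheme for minimum weight triangulation of convex polygons. \emph{Algorithmica}, 21(3), 1998.
\bibitem{MR08} W.~Mulzer and G.~Rote. Minimum-weight triangulation is NP-hard. \emph{J. ACM}, 55(2), 2008.
\bibitem{NP85} J.~Ne\v{s}et\v{r}il and S.~Poljak. On the complexity of the subgraph problem. \emph{Comment. Math. Univ. Carolin.}, 26(2), 1985.
\bibitem{Okh14} A.~Okhotin. Parsing by matrix multiplication generalized to Boolean grammars. \emph{Theoret. Comput. Sci.}, 516, 2014.
\bibitem{Sav70} W.~J. Savitch. Relationships between nondeterministic and deterministic tape complexities. \emph{J. Comput. Syst. Sci.}, 4(2), 1970.
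\bibitem{Wit26} Unpredictability in fine-grained complexity: The linear and quasilinear witness hypotheses. arXiv:2612.19657, 2026.
\bibitem{Val75} L.~G. Valiant. General context-free recognition in less than cubic time. \emph{J. Comput. Syst. Sci.}, 10(2), 1975.
\bibitem{Yao80} F.~F. Yao. Efficient dynamic programming using quadrangle inequalities. In \emph{STOC}, 1980.
\end{thebibliography}

\end{document}
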